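\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\newtheorem*{problem*}{Problem}

\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mc{M}}
\newcommand{\N}{\mc{N}}
\newcommand{\X}{\mc{X}}
\newcommand{\Y}{\mc{Y}}
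\newcommand{\OO}{\mc{O}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\dv}{\on{div}}
\newcommand{\ev}{\on{ev}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\pp}{\pi_{1}^{(p')}}
\newcommand{\s}{\subseteq}
\renewcommand{\hat}{\widehat}
\renewcommand{\phi}{\varphi}

\title{The image of the anabelian functor for curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Saïdi and Tamagawa proved that a hyperbolic curve over a finite field of characteristic $p$ is determined by its geometrically prime-to-$p$ fundamental group. We determine which groups occur. They are the extensions attached to those Galois sections of the moduli stack of curves whose $\ell$-adic Lefschetz numbers, on all finite étale covers of the universal configuration spaces, are non-negative rational numbers. A single prime $\ell\neq p$ is enough, and there are no restrictions on the type of the curve or on the finite field. As a consequence, we obtain a characterization of the zeta functions of curves of given genus.
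\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The image of the fundamental group functor}

Let $k$ be a finite field with $q$ elements and characteristic $p$. A \emph{curve of type $(g,r)$} is a complement $U=X\setminus S$, where $X$ is a smooth, proper, geometrically connected curve of genus $g$ and $S$ is an étale divisor of degree $r$. We always assume that it is hyperbolic, i.e. $2g-2+r>0$.

The scheme $U$ can be recovered from $\pi_{1}(U)$. This is due to Tamagawa \cite{tam97} in the affine case and to Mochizuki \cite{moc07} in the proper one. In the introductions of \cite{st09} and \cite{st18}, Saïdi and Tamagawa point out that Grothendieck's program \cite{gro97} also requires us to determine the \emph{image} of the functor $U\mapsto\pi_{1}(U)$. Since the structure of $\pi_{1}(U_{\bar{k}})$ is unknown, they replace it with its maximal prime-to-$p$ quotient $\Delta$. This is the prime-to-$p$ completion of a surface group, and it depends only on $(g,r)$. We get an extension
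\[1\to\Delta\to\pp(U)\to G_{k}\to 1,\]
and they prove that nothing is lost.

\begin{theorem*}[{\cite[Theorem 1]{st09}}]
	If $U,V$ are hyperbolic curves over $k$, every isomorphism of profinite groups $\pp(U)\simeq\pp(V)$ comes from an isomorphism of schemes $U\simeq V$.
\end{theorem*}

An extension of $G_{k}=\hat{\Z}$ by $\Delta$ is given by a single outer automorphism of $\Delta$. The question of the image thus takes a concrete form.

\begin{problem*}
	Which extensions of $G_{k}$ by $\Delta$ are of the form $\pp(U)$?
\end{problem*}

For abelian varieties over $k$, uniqueness is Tate's isogeny theorem \cite{tat66} and existence is Honda's theorem \cite{hon68}. The problem asks for the analogue of the latter. As far as we know, the results available for curves all start from a curve which is already given. The methods of Uchida \cite{uch77} and Tamagawa recover the addition of a function field which is known to exist. The closest result to ours is Tamagawa's criterion \cite[Propositions 2.8, 3.8]{tam97}, which uses Lefschetz numbers of covers to recognize the rational points of a given curve among its Galois sections. We use Lefschetz numbers to produce the curve itself.

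\subsection{Positive sections}

Let $\M$ be the moduli stack of curves of type $(g,r)$ over the ring of Witt vectors $W=W(k)$, and write $\Gamma=\pi_{1}(\M)$. This is the arithmetic mapping class group, and it plays the role that the symplectic similitude group has for abelian varieties. We have a surjection $\deg:\Gamma\to\pi_{1}(\on{Spec}W)=\hat{\Z}$. A Galois section of $\M$ is the same thing as an element $\sigma\in\Gamma$ of degree $1$, and we call such an element a \emph{section}.

The universal curve gives an extension
\[1\to\Delta\to E\to\Gamma\to 1.\]
If $\sigma$ is a section, let $\Pi_{\sigma}\s E$ be the inverse image of the closed subgroup generated by $\sigma$. It is an extension of $G_{k}$ by $\Delta$. If $\sigma$ is the Frobenius element of a curve $U\in\M(k)$, then $\Pi_{\sigma}=\pp(U)$. There are uncountably many conjugacy classes of sections, and only finitely many curves.

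Let $\M_{n}\to\M$ be the universal configuration space of $n$ unordered points, i.e. the stack of curves $U$ with a subscheme $T\s U$ finite étale of degree $n$ over the base. If $\Y\to\M_{n}$ is a finite étale cover and $f:\Y\to\M$ is the projection, the sheaves $R^{i}f_{!}\Q_{\ell}$ are lisse, see Proposition~\ref{facts}. Hence a section has a Lefschetz number
\[\Lambda_{\sigma}(\Y)=\sum_{i}(-1)^{i}\on{tr}\left(\sigma\mid R^{i}f_{!}\Q_{\ell}\right)\in\Q_{\ell}.\]

\begin{definition*}
	Fix a prime $\ell\neq p$. A section $\sigma$ is \emph{positive} if $\Lambda_{\sigma}(\Y)$ is a non-negative rational number for every $n$ and every finite étale cover $\Y\to\M_{n}$.
\end{definition*}

For instance, if $r=0$ then $\Lambda_{\sigma}(\M_{1})=1+q-\on{tr}(\sigma\mid\on{H}^{1}(\Delta,\Q_{\ell}))$. The Frobenius element of a curve is positive, because its Lefschetz numbers count rational points.

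\subsection{Results of the paper}

We prove that this necessary condition is sufficient.

\begin{TA}[\ref{main}]
	If $\sigma$ is a positive section, there exist a curve $U$ of type $(g,r)$ over $k$ and an isomorphism $\pp(U)\simeq\Pi_{\sigma}$ over $G_{k}$.
\end{TA}

Together with the theorem of Saïdi and Tamagawa, this gives a classification of hyperbolic curves in the style of Honda and Tate.

\begin{TB}[\ref{image}]
	An extension of $G_{k}$ by $\Delta$ comes from a curve of type $(g,r)$ over $k$ if and only if it is isomorphic to $\Pi_{\sigma}$ for some positive section $\sigma$.

	The map $U\mapsto\pp(U)$ is a bijection from curves of type $(g,r)$ over $k$, up to isomorphism of schemes, to the groups $\Pi_{\sigma}$ with $\sigma$ positive, up to isomorphism of profinite groups.
\end{TB}

A classical way of excluding a candidate for the zeta function of a curve is to show that it would have a negative number of closed points of some degree, see for instance \cite{ser83}. Once the same test is imposed on the covers of configuration spaces, it becomes complete.

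\begin{TC}[\ref{zeta}]
	Let $g\geq 2$ and $r=0$. A polynomial is the numerator of the zeta function of a curve of genus $g$ over $k$ if and only if it is equal to $\det(1-t\sigma\mid\on{H}^{1}(\Delta,\Q_{\ell}))$ for some positive section $\sigma$.
\end{TC}

In particular integrality, independence of $\ell$ and the Riemann hypothesis for this polynomial are consequences of positivity. We do not assume any of them.

Let us describe the proof of Theorem A. Every section is a limit of Frobenius elements of curves over extensions of $k$. In Section~\ref{sapprox} we use positivity to mark, on these curves, a fixed number of closed points of each degree in such a way that the unmarked points are $\ell$-adically negligible. In the limit we find a set of places and a multiplicative group of would-be rational functions, but no addition. The $L$-series still satisfy their functional equations, and in Section~\ref{spoisson} we turn these into a Poisson formula. In Section~\ref{sfield} we deduce that the functions with bounded poles form a union of additive groups, and we extract a function field from them. Section~\ref{slimit} puts the pieces together.

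Several ideas are borrowed. Configuration spaces are used to reach the open subsets of a curve in Mochizuki's theory of cuspidalization \cite{moc07}. The passage from a functional equation to a summation formula goes back to Hamburger's converse theorem \cite{ham21}, and we carry it out by reading Tate's thesis backwards. The additive groups are found with the clique argument of Bruck \cite{bru63} and Bose \cite{bos63}.

We point out three things that we do not prove.
\begin{itemize}
	\item Our results concern the quotient $\pp(U)$. They do not describe the full group $\pi_{1}(U_{\bar{k}})$.
	\item Theorem A says that $\sigma$ is conjugate to a Frobenius element in $\on{Out}(\Delta)$. We do not claim that they are conjugate in $\Gamma$.
	\item The proof uses $\M_{n}$ for all $n$. We do not know whether $n=1$ is enough.
\end{itemize}

In Appendix~\ref{app} we collect the standard facts about moduli stacks that we need.

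\subsection{Conventions and notations}

We write $k_{m}$ for the extension of $k$ of degree $m$. Frobenius elements are geometric, both in the identification $G_{k}=\hat{\Z}$ and in class field theory. The degree of a place of a function field is taken over its full field of constants.

Finite étale covers of stacks are representable, and we omit base points. The only reason for working over $W$ is that covers are then automatically tame along the boundary. Homomorphisms and characters of topological groups are continuous. We fix a non-trivial character $\psi$ of $\F_{p}$, and $\Tr$ denotes the trace from a finite field to $\F_{p}$. We fix embeddings of $\overline{\Q}$ in $\mathbb{C}$ and in $\overline{\Q}_{\ell}$.

\section{Approximating a positive section by curves}\label{sapprox}

A section defines an $\ell$-adic measure on each configuration space. If the section is positive, a set of total mass zero can be ignored. We use this to find curves which, $\ell$-adically, have very few points.

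A \emph{configuration cover} is a stack $\N$ with a finite étale morphism to some $\M_{n}$. A \emph{point} of $\N$ is an object $x\in\N(k_{m})$ for some $m\geq 1$. It gives a curve $U$ over $k_{m}$, a divisor $T\s U$ and a Frobenius element $\Fr_{x}$ of degree $m$, well defined up to conjugation. We write $\N_{d}\to\N$ for the stack which classifies, in addition, an étale divisor $T'\s U\setminus T$ of degree $d$. It is again a configuration cover, via $T\cup T'$.

\begin{definition}
	A $\Q_{\ell}$-valued function $u$ on the points of $\N$ is \emph{continuous} (resp. \emph{locally constant}) if, on each connected component of $\N$, it is obtained by evaluating at $\Fr_{x}$ a continuous (resp. locally constant) class function on the fundamental group. An \emph{indicator} is a locally constant function with values in $\{0,1\}$.
\end{definition}

Frobenius elements are dense by Proposition~\ref{facts}. The class function is therefore unique and has the same sup norm as $u$, and we denote it by $u$ too. Pullbacks of continuous functions are continuous. So is the function $u^{(j)}(x)=u(x_{k_{mj}})$, which corresponds to $\gamma\mapsto u(\gamma^{j})$.

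\begin{lemma}\label{push}
	Let $\N$ be a configuration cover, $\Y\to\N_{d}$ a finite étale cover with $d\geq 0$, and $f:\Y\to\N$ the projection. If $u$ is continuous on $\Y$, then
	\[f_{!}u(x)=\sum_{y\in\Y_{x}(k_{m})}u(y),\qquad x\in\N(k_{m}),\]
	is continuous on $\N$, and $\sup|f_{!}u|\leq\sup|u|$.
	\begin{proof}
		The bound is the ultrametric inequality. Every continuous function is a uniform limit of locally constant ones, hence we may assume that $u$ is locally constant. On each component of $\Y$, it is then a $\overline{\Q}_{\ell}$-linear combination of trace functions of lisse sheaves. We conclude by the Grothendieck--Lefschetz trace formula and Proposition~\ref{facts}.(ii).
	\end{proof}
\end{lemma}

From now until the end of this section, $\sigma$ is a positive section. If $u$ is continuous on $\N$ and $f:\N\to\M$ is the projection, define
\[\int_{\N}u=(f_{!}u)(\sigma).\]
This is a bounded linear functional, it is compatible with the pushforwards of Lemma~\ref{push}, and $\int_{\N}1=\Lambda_{\sigma}(\N)$. If $w$ is continuous on $\M$, then $\int_{\N}wu=w(\sigma)\int_{\N}u$.

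\begin{lemma}\label{null}
	Let $\eta$ be an indicator on a configuration cover $\N$. Then $\int_{\N}\eta$ is a non-negative rational number. If it is zero, then $\int_{\N}\eta u=0$ for every continuous $u$.
	\begin{proof}
		For the first part, we may assume that $\N$ is connected and that $\eta$ is the indicator of the conjugacy class of an element $c$ of a finite quotient $\alpha:\pi_{1}(\N)\to G$. Let $\Y\to\N$ be the cover defined by the set $G$ with the action
		\[\gamma\cdot a=\alpha(\gamma)\,a\,c^{-\deg\gamma}.\]
		If $\deg\gamma\equiv 1$ modulo $|G|$, the number of fixed points of $\gamma$ is $|C_{G}(c)|\,\eta(\gamma)$, where $C_{G}(c)$ is the centralizer. Thus the pushforwards to $\M$ of $1_{\Y}$ and of $|C_{G}(c)|\,\eta$ agree at all Frobenius elements in a neighbourhood of $\sigma$. It follows that $|C_{G}(c)|\int_{\N}\eta=\Lambda_{\sigma}(\Y)$.

		Assume now that $\int_{\N}\eta=0$. If $u$ is an indicator, the first part gives $0\leq\int_{\N}\eta u\leq\int_{\N}\eta=0$. The general case follows by linearity and uniform approximation.
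	\end{proof}
\end{lemma}

For a point $x$ of $\M$, let $\nu_{j}(x)$ be the number of closed points of degree $j$ of the corresponding curve $U$.

\begin{lemma}\label{aj}
	The function $\nu_{j}$ is continuous, and $a_{j}=\nu_{j}(\sigma)$ is a non-negative integer.
	\begin{proof}
		On $\M_{jn}$, consider the indicator of the condition that Frobenius acts on $T$ with $n$ cycles of length $j$. Its pushforward to $\M$ is $\binom{\nu_{j}}{n}$. Taking $n=1$, we see that $\nu_{j}$ is continuous and that $a_{j}\in\Q_{\geq 0}$. Moreover, $\binom{a_{j}}{n}\geq 0$ for every $n$. If $a_{j}$ were not an integer, this would fail for $n=\lceil a_{j}\rceil+1$.
	\end{proof}
\end{lemma}

\begin{proposition}[Approximation]\label{approx}
	Let $N\geq 1$ be an integer and $\Gamma'\s\Gamma$ an open normal subgroup. There exist an integer $m$, a curve $U\in\M(k_{m})$ and a finite set $T$ of closed points of $U$ with the following properties.
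	\begin{enumerate}[(a)]
		\item The Frobenius element of $U$ is conjugate to $\sigma$ in $\Gamma/\Gamma'$.
		\item The set $T$ consists of exactly $a_{j}$ points of degree $j$ for each $j\leq N$.
		\item Let $j\leq N$, and consider a quotient of $\pp(U\setminus T)$ of order at most $N$. The number of points of $(U\setminus T)(k_{mj})$ whose Frobenius lies in a given conjugacy class of this quotient is divisible by $\ell^{N}$.
	\end{enumerate}
	\begin{proof}
		{\bf Step 1:} choice of a configuration cover. Put $n=\sum_{j\leq N}ja_{j}$, and let $\eta_{0}$ be the indicator on $\M_{n}$ of conditions (a) and (b). Its pushforward to $\M$ is $\prod_{j\leq N}\binom{\nu_{j}}{a_{j}}$ times the indicator of (a), hence $\int_{\M_{n}}\eta_{0}=1$.

		Let $1\to\Delta_{n}\to E_{n}\to\pi_{1}(\M_{n})\to 1$ be the extension attached to the universal curve $U\setminus T$ in Proposition~\ref{facts}.(iii). Since $\Delta_{n}$ is finitely generated, the intersection $\Delta_{n}'$ of its open normal subgroups of index at most $N$ is open. Choose an open normal subgroup $E'\s E_{n}$ such that $E'\cap\Delta_{n}\s\Delta_{n}'$ and $\eta_{0}$ factors through $H=E_{n}/E'\Delta_{n}$.

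		Since $\int\eta_{0}\neq 0$, there exists $c\in H$ with $\eta_{0}(c)=1$ such that the indicator of the conjugacy class of $c$ has non-zero integral. Let $\N\to\M_{n}$ be the connected cover associated with the subgroup $\langle c\rangle\s H$, and let $\eta$ be the indicator on $\N$ of the element $c\in\langle c\rangle$. The pushforward of $\eta$ to $\M_{n}$ is $[C_{H}(c):\langle c\rangle]$ times the indicator of the class of $c$. Hence $\int_{\N}\eta\neq 0$, and every point with $\eta(x)=1$ satisfies (a) and (b).

		Let $G\s E_{n}/E'$ be the inverse image of $\langle c\rangle$. It is a quotient of $\pi_{1}(\N_{1})$. Write $f_{d}:\N_{d}\to\N$ for the projection. If $v$ is the indicator on $\N_{1}$ of a conjugacy class of $G$ and $j\leq N$, define a continuous function on $\N$ by
		\[\phi_{v,j}=(f_{1!}v)^{(j)},\qquad\text{i.e.}\qquad\phi_{v,j}(x)=\sum_{y\in(U\setminus T)(k_{mj})}v(y).\]
		There are finitely many such functions.

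		{\bf Step 2:} $\int_{\N}\eta\,\phi_{v,j}\,u=0$ for every continuous $u$. For $d\mid j$, let $\eta_{d}$ be the indicator on $\N_{d}$ of the condition that $T'$ is a single closed point, and let
		\[w_{d}=\sum_{y\in T'(k_{mj})}v(y).\]
		The function $w_{d}$ is continuous by Lemma~\ref{push}, since the universal divisor $T'$ is finite étale over $\N_{d}$ and maps to $\N_{1}$. Grouping the points $y$ according to the closed point on which they lie, we get $\phi_{v,j}=\sum_{d\mid j}f_{d!}(\eta_{d}w_{d})$, and thus
		\[\int_{\N}\eta\,\phi_{v,j}\,u=\sum_{d\mid j}\int_{\N_{d}}\eta\,\eta_{d}\,w_{d}\,u.\]
		If $\eta(x)=1$, the curve $U\setminus T$ has $\nu_{d}(x)-a_{d}$ closed points of degree $d$. Therefore
		\[\int_{\N_{d}}\eta\,\eta_{d}=\int_{\N}(\nu_{d}-a_{d})\,\eta=(\nu_{d}(\sigma)-a_{d})\int_{\N}\eta=0,\]
		and we conclude by Lemma~\ref{null}.

		{\bf Step 3:} there is a point $x$ of $\N$ with $\eta(x)=1$ at which all the $\phi_{v,j}$ are divisible by $\ell^{N}$. These conditions define an open subset of $\pi_{1}(\N)$. If there is no such point, this subset is empty by density of Frobenius elements. Order the pairs $(v,j)$, and consider the open and closed set on which $(v,j)$ is the first pair with $\phi_{v,j}\notin\ell^{N}\Z_{\ell}$. Define $u_{v,j}$ to be $1/\phi_{v,j}$ on this set and $0$ elsewhere. These are continuous class functions, and $\eta=\sum\eta\,\phi_{v,j}u_{v,j}$. Step 2 gives $\int_{\N}\eta=0$, a contradiction.

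		{\bf Step 4:} the point $x$ satisfies (c). The group $\Pi=\pp(U\setminus T)\s E_{n}$ is generated by $\Delta_{n}$ and a lift of $\Fr_{x}$, hence it surjects on $G$. The Frobenius elements of two points $y,y'\in(U\setminus T)(k_{mj})$ lie in the same coset of $\Delta_{n}$, and this coset is stable under conjugation by $\Pi$. If they are conjugate in $G$, then up to conjugation in $\Pi$ they differ by an element of $E'\cap\Delta_{n}\s\Delta_{n}'$. They are then conjugate in every quotient of $\Pi$ of order at most $N$. It follows that the number in (c) is a sum of some of the integers $\phi_{v,j}(x)$.
	\end{proof}
\end{proposition}

\section{A Poisson formula without a field}\label{spoisson}

The curves of Proposition~\ref{approx} are defined over different fields and there are no maps between them. What passes to the limit is their tame class field theory. In this section and in the next one we study the resulting structure abstractly. Here $k$ is any finite field with $q$ elements and $g\geq 0$ is any integer.

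\begin{definition}
	A \emph{system of places} over $k$ is a non-empty set $C$ together with, for every $z\in C$, a finite extension $k_{z}/k$ of degree $d_{z}$ and an exact sequence of abelian groups
	\[1\to k_{z}^{*}\to J_{z}\xrightarrow{v_{z}}\Z\to 0.\]
	We require that there are finitely many places of each degree.
\end{definition}

Let $J$ be the restricted product of the groups $J_{z}$ with respect to the $k_{z}^{*}$, and $\OO=\prod_{z}k_{z}^{*}$ its maximal compact subgroup. An element $a\in J$ has a divisor $\dv a=\sum v_{z}(a)z$ and a degree $\sum d_{z}v_{z}(a)$. Write $J^{0}$ for the elements of degree $0$. A \emph{lattice} is a subgroup $F\s J^{0}$ such that $F\cap\OO=k^{*}$ and $J^{0}/F\OO$ is finite.

Choose elements $\varpi_{z}\in J_{z}$ with $v_{z}(\varpi_{z})=1$. If $\chi$ is a character of $J$, let $\Sigma_{\chi}$ be the finite set of places such that $\chi$ is non-trivial on $k_{z}^{*}$, and define
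\[L(\chi,t)=\prod_{z\notin\Sigma_{\chi}}\left(1-\chi(\varpi_{z})t^{d_{z}}\right)^{-1},\qquad\tau_{z}(\chi)=\chi(\varpi_{z})\sum_{a\in k_{z}^{*}}\chi(a)^{-1}\psi(\Tr a).\]

\begin{definition}\label{selfdual}
	A lattice $F$ is \emph{self-dual of genus $g$} if there exist $b,\delta\in J$, of degrees $1$ and $2g-2$ respectively, such that the following holds for the characters $\chi$ of the profinite group $J/Fb^{\Z}\simeq J^{0}/F$.
	\begin{enumerate}[(i)]
		\item The series $P(t)=(1-t)(1-qt)L(1,t)$ is a polynomial, and so is $L(\chi,t)$ for $\chi\neq 1$.
		\item We have
		\begin{equation}\label{fe}
			L(\chi,t)=\chi(\delta)\,q^{g-1}t^{2g-2}\prod_{z\in\Sigma_{\chi}}\left(\tau_{z}(\chi)t^{d_{z}}\right)\cdot L\left(\chi^{-1},\frac{1}{qt}\right).
		\end{equation}
	\end{enumerate}
\end{definition}

\begin{example}\label{classical}
	Let $K$ be a function field of genus $g$ with field of constants $k$. Its places form a system, with $J_{z}=K_{z}^{*}/(1+\mathfrak{m}_{z})$, and $K^{*}$ is a self-dual lattice of genus $g$. Indeed, (\ref{fe}) is the functional equation of tame Hecke characters, with $\delta=(\omega/d\varpi_{z})_{z}$ for a non-zero differential $\omega$. For $\chi\neq 1$, the degree of $L(\chi,t)$ is $2g-2+\sum_{z\in\Sigma_{\chi}}d_{z}$. See \cite[Chapter VII]{wei74} and \cite[§ 3]{tat79}.

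	The inverse image in $J^{0}$ of the $p$-primary part of $J^{0}/K^{*}$ is a self-dual lattice too. This is the one which is visible from $\pp$, so we cannot expect $F$ itself to be the multiplicative group of a field.
\end{example}

For a divisor $D=\sum D_{z}z$, put
\[Q_{D}=q^{\deg D+1-g},\qquad F(D)=\{f\in F\mid\dv f+D\geq 0\}.\]
The set $F(D)$ is finite, since there are finitely many effective divisors of each degree. For $f\in F(D)$, define the leading coefficient $\ev_{D,z}(f)\in k_{z}$ to be $f_{z}\varpi_{z}^{D_{z}}$ if $v_{z}(f)=-D_{z}$, and $0$ otherwise. Set $\ev_{D,z}(0)=0$. If $\Sigma\s C$ is finite, we get a map
\[\ev_{D,\Sigma}:F(D)\cup\{0\}\to V_{\Sigma}=\bigoplus_{z\in\Sigma}k_{z}.\]

\begin{proposition}\label{poisson}
	Let $F$ be a self-dual lattice of genus $g$. There exists an integer $h\geq 1$ with the following properties.
	\begin{enumerate}[(i)]
		\item If $\deg D>2g-2$, then $|F(D)|=h(Q_{D}-1)$.
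		\item For every $D$, every finite $\Sigma$ and every additive character $\lambda$ of $V_{\Sigma}$,
		\[h+\sum_{f\in F(D)}\lambda(\ev_{D,\Sigma}f)\in Q_{D}\,\Z_{\geq 0}.\]
	\end{enumerate}
	\begin{proof}
		Identify $J_{z}$ with the quotient of $k_{z}((\varpi_{z}))^{*}$ by the principal units, and let $\A$ be the restricted product of the fields $k_{z}((\varpi_{z}))$. Lift $\delta$ to $\A^{*}$. We take Fourier transforms with respect to the characters $x\mapsto\psi(\Tr\on{res}(x\delta_{z}\,d\varpi_{z}))$ and their self-dual measures. The subgroup $\A(D)=\{x\mid v_{z}(x)\geq -D_{z}\text{ for all }z\}$ has volume $Q_{D}$ and annihilator $\A(\dv\delta-D)$.

		Let $\Phi=\prod_{z}\Phi_{z}$ be a Schwartz--Bruhat function on $\A$ which is invariant under multiplication by principal units. The same is then true for $\hat{\Phi}$, and both define functions on $J$. We claim that
		\begin{equation}\label{sum}
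			h\,\Phi(0)+\sum_{f\in F}\Phi(f)=h\,\hat{\Phi}(0)+\sum_{f\in F}\hat{\Phi}(f),\qquad\text{where }h=\frac{P(1)}{[J^{0}:F\OO]}.
		\end{equation}

		Give $\OO$ volume $1$ and, for $\chi$ as in Definition~\ref{selfdual}, consider the formal Laurent series
		\[Z(\Phi,\chi,t)=\int_{J}\Phi(a)\chi(a)t^{\deg a}\,da.\]
		Write $c(\Phi,\chi)$ for its constant term. The series is the product of the local zeta integrals, hence it is $L(\chi,t)$ times a Laurent polynomial. For $\chi=1$, the value of this Laurent polynomial at $t=1$ is $\Phi(0)$. The constant in Tate's local functional equation at $z$ is $\chi(\delta_{z})(q^{1/2}t)^{d_{z}v_{z}(\delta)}$, multiplied by $\tau_{z}(\chi)t^{d_{z}}$ if $z\in\Sigma_{\chi}$, see \cite[§ 3.2]{tat79}. The product of these constants is the factor appearing in (\ref{fe}). We get an equality of rational functions
		\[Z(\Phi,\chi,t)=Z\left(\hat{\Phi},\chi^{-1},\frac{1}{qt}\right).\]

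		If $\chi\neq 1$ both sides are Laurent polynomials, thus $c(\Phi,\chi)=c(\hat{\Phi},\chi^{-1})$. If $\chi=1$, we read the pole at $t=1$ on the left and the pole at $t=1/q$ on the right, and we find
		\[Z(\Phi,1,t)=\Theta(t)+\frac{P(1)}{q-1}\left(\frac{\hat{\Phi}(0)}{1-qt}-\frac{\Phi(0)}{1-t}\right)\]
		with $\Theta$ a Laurent polynomial. The constant terms of the expansions at $t=0$ and $t=\infty$ are $c(\Phi,1)$ and $c(\hat{\Phi},1)$ respectively, hence
		\[c(\Phi,1)+\frac{P(1)}{q-1}\Phi(0)=c(\hat{\Phi},1)+\frac{P(1)}{q-1}\hat{\Phi}(0).\]
		Fourier inversion for the locally constant function $a\mapsto\sum_{f}\Phi(af)$ on $J^{0}/F$ gives
		\[\sum_{\chi}c(\Phi,\chi)=\frac{[J^{0}:F\OO]}{q-1}\sum_{f\in F}\Phi(f),\]
		and similarly for $\hat{\Phi}$. Summing over $\chi$, we obtain (\ref{sum}).

		Now take for $\Phi$ the character of $\A(D)$ obtained by applying $\lambda$ to the leading coefficients at $\Sigma$, extended by zero. Then $\hat{\Phi}$ is $Q_{D}$ times the characteristic function of a coset of $\A(\dv\delta-D)$. If $\lambda=1$ this is the trivial coset, and it contains no element of $F$ when $\deg D>2g-2$. This gives the formula in (i).

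		Taking $D$ effective of large degree, we have $1\in F(D)$ and thus $h>0$. Moreover
		\[|F(D+\dv b)|-q\,|F(D)|=h(q-1),\]
		and $k^{*}$ acts freely on both sets, hence $h$ is an integer. Part (ii) now follows from (\ref{sum}).
	\end{proof}
\end{proposition}

\section{Recovering the addition}\label{sfield}

If $h=1$, Proposition~\ref{poisson} says that the leading coefficients of $F(D)\cup\{0\}$ have the Fourier transform of a subgroup. In general they behave like a union of $h$ subgroups, and the next lemma shows that they are one. After the first paragraph, its proof is the argument used by Bruck \cite{bru63} and Bose \cite{bos63} to find the lines of a net.

\begin{lemma}\label{net}
	For every integer $h\geq 1$ there exists $Q_{0}>h^{3}$ with the following property. Let $V$ be a finite $\F_{p}$-vector space, $Q\geq Q_{0}$ a power of $p$ and $\Omega\s V\setminus\{0\}$ a subset with $h(Q-1)$ elements. Suppose that
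	\[h+\sum_{u\in\Omega}\lambda(u)\in Q\,\Z_{\geq 0}\]
	for every character $\lambda$ of $V$. Then $\Omega\cup\{0\}$ is the union of $h$ subgroups of order $Q$ with pairwise trivial intersections. Every subgroup of order greater than $h^{3}$ contained in $\Omega\cup\{0\}$ lies in one of them.
	\begin{proof}
		Let $A$ be the function equal to $h$ at $0$, to $1$ on $\Omega$ and to $0$ elsewhere. Its Fourier transform $\hat{A}$ is real, thus $\Omega=-\Omega$. The Fourier transform of $A*A-QA$ is $\hat{A}(\hat{A}-Q)\geq 0$. Hence, for every $u\in V$,
		\[|A*A(u)-QA(u)|\leq A*A(0)-QA(0)=h^{2}-h.\]
		Consider the graph on $V$ in which two vertices are adjacent if their difference lies in $\Omega$. We write $O(1)$ for quantities bounded in terms of $h$, and we assume that $Q$ is large. The inequality shows that two distinct, non-adjacent vertices have at most $h^{2}-h$ common neighbours, while two adjacent ones have $Q+O(1)$.

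		{\bf Every edge lies in a large clique.} For $u\in\Omega$, let $\Omega_{u}$ be the set of neighbours of $u$ in $\Omega$. If $u_{1},\dots,u_{s}\in\Omega$ are distinct and pairwise non-adjacent, with $s\leq h+1$, the union of the sets $\Omega_{u_{i}}\cup\{u_{i}\}$ has $sQ+O(1)$ elements. Since $|\Omega|=hQ+O(1)$, we have $s\leq h$, and the family can be enlarged if $s<h$. Extend a given $u_{1}\in\Omega$ to such a family $u_{1},\dots,u_{h}$. Any two elements of $\Omega_{u_{1}}\setminus\bigcup_{i>1}\Omega_{u_{i}}$ are adjacent, since otherwise they would form with $u_{2},\dots,u_{h}$ a family of size $h+1$. Adding $0$ and $u_{1}$, we get a clique of size $Q+O(1)$. By translation, every edge lies in such a clique.

		{\bf Lines.} Call a maximal clique a \emph{line} if it has more than $2Q/3$ vertices. The union of two distinct maximal cliques contains a non-adjacent pair, hence they share at most $h^{2}-h$ vertices. If an edge lay on two lines, its endpoints would have at least $4Q/3-O(1)$ common neighbours. Thus every edge lies on exactly one line, and every line has $Q+O(1)$ vertices. The lines through $0$ induce a partition of $\Omega$, so there are exactly $h$ of them.

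		{\bf Lines through $0$ are subgroups.} Let $B$ be one of them. For $w\in B$, the translate $B-w$ is a line through $0$. It follows that the stabilizer $B_{0}$ of $B$ under translations has at least $|B|/h\geq 2$ elements. All the lines $B-w$ contain $B_{0}$, hence they coincide, and $B$ is a subgroup. Its order is a power of $p$ of the form $Q+O(1)$, thus it is $Q$.

		Finally, a subgroup $B'\s\Omega\cup\{0\}$ is a clique. If $|B'|>h^{3}$, it meets some line $B$ through $0$ in more than $h^{2}$ vertices. A vertex of $B'\setminus B$ would have at least $h^{2}$ common neighbours with each vertex of $B$. It would then be adjacent to all of them, against the maximality of $B$. Hence $B'\s B$.
	\end{proof}
\end{lemma}

The addition will be that of the ring
\[R=\prod_{z\in C}k_{z}\Big/\bigoplus_{z\in C}k_{z}.\]
Almost all the components of an element of $J$ lie in $k_{z}^{*}$, so there is a natural homomorphism $J\to R^{*}$.

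\begin{lemma}\label{inj}
	If $F$ is a self-dual lattice, then $C$ is infinite and $F\to R^{*}$ is injective.
	\begin{proof}
		By Proposition~\ref{poisson}.(i) the number of effective divisors grows exponentially with the degree, hence $C$ is infinite.

		Suppose that $f\neq 1$ is in the kernel, i.e. $f_{z}=1$ outside a finite set $\Sigma_{0}$. Then $f\notin k^{*}$, thus $\dv f\neq 0$ and $f$ has infinite order. Choose $D$ supported on $\Sigma_{0}$ with $D_{z}>-v_{z}(f^{i})$ for all $z\in\Sigma_{0}$ and $0\leq i\leq h$. Let $\Sigma$ be so large that $\ev_{D,\Sigma}$ does not vanish at any element of $F(D)$. Define $A:V_{\Sigma}\to\Z$ by $A(0)=h$ and $A(u)=|\ev_{D,\Sigma}^{-1}(u)|$ for $u\neq 0$. Its Fourier transform is non-negative by Proposition~\ref{poisson}.(ii), hence $A(u)\leq A(0)=h$ for every $u$. But the $h+1$ elements $1,f,\dots,f^{h}$ have the same image in $V_{\Sigma}$.
	\end{proof}
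\end{lemma}

An \emph{automorphism} of a system of places is a permutation $\gamma$ of $C$ together with isomorphisms of fields $k_{z}\to k_{\gamma z}$ and of groups $J_{z}\to J_{\gamma z}$, compatible with the exact sequences. We do not ask it to be the identity on $k$. It acts on $J$ and on the ring $R$.

\begin{proposition}\label{field}
	Let $F$ be a self-dual lattice of genus $g$. There exists a subfield $K\s R$ contained in $F\cup\{0\}$ such that
	\begin{enumerate}[(i)]
		\item $K$ is a function field of genus $g$ with field of constants $k$,
		\item $z\mapsto v_{z}$ is a bijection from $C$ to the normalized valuations of $K$, and $f\mapsto f_{z}$ identifies the residue field of $v_{z}$ with $k_{z}$,
		\item $K$ is stable under every automorphism of the system which preserves $F$.
	\end{enumerate}
	\begin{proof}
		We view $F$ as a subset of $R$ thanks to Lemma~\ref{inj}. Say that a divisor $D$ is \emph{large} if $\deg D>2g-2$ and $Q_{D}$ is at least the constant $Q_{0}$ of Lemma~\ref{net}.

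		{\bf Step 1:} blocks. Let $D$ be large. There are finitely many formal $\F_{p}$-linear combinations of elements of $F(D)$, and one of them vanishes in $R$ if and only if the corresponding combination of leading coefficients vanishes at almost all places. We can thus find a finite set $\Sigma$ such that $\ev_{D,\Sigma}$ extends to an additive embedding in $V_{\Sigma}$ of the span of $F(D)\s R$. By Proposition~\ref{poisson} and Lemma~\ref{net}, $F(D)\cup\{0\}$ is the union of $h$ additive subgroups of $R$ of order $Q_{D}$, with pairwise trivial intersections. We call them the \emph{blocks} of $D$. They are the only additive subgroups of order at least $Q_{D}$ contained in $F(D)\cup\{0\}$. In particular, they depend on no choices.

		{\bf Step 2:} for every $z\in C$, the map $\ev_{D,z}$ is additive on each block. Apply Lemma~\ref{net} to the image of $F(D)$ in $V_{\Sigma\cup\{z\}}$. The $h$ subgroups that we find project injectively to $V_{\Sigma}$, hence their projections are the images of the blocks. In other words, the graph of $\ev_{D,z}$ over each block is a subgroup.

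		{\bf Step 3:} restriction of blocks. Suppose that $D-z$ is large and let $B$ be a block of $D$. The kernel of $\ev_{D,z}:B\to k_{z}$ is $B\cap(F(D-z)\cup\{0\})$, and it has order at least $Q_{D}/|k_{z}|=Q_{D-z}$. Hence it is a block of $D-z$, and $\ev_{D,z}:B\to k_{z}$ is surjective. By induction, if $D\leq D'$ are large, every block of $D'$ meets $F(D)\cup\{0\}$ in a block of $D$.

		{\bf Step 4:} the field. For $D$ large and effective, let $B(D)$ be the block containing $1$. By step 3 these groups increase with $D$, so their union $K$ is an additive group. Step 3 also shows that $K\cap(F(D)\cup\{0\})$ is a block of $D$ for every large $D$, effective or not, and we still denote it by $B(D)$.

		Let $f\in K$ be non-zero. If $D$ is large and effective with $f\in B(D)$, then $f^{-1}B(D)$ is a block of the effective divisor $D+\dv f$, and it contains $1$. Thus $f^{-1}K\s K$, and $K$ is a field. An automorphism which preserves $F$ sends blocks to blocks and fixes $1$, and this proves (iii).

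		{\bf Step 5:} the places. Since $C$ is infinite, we can prescribe finitely many coefficients of a divisor of arbitrarily large degree. Given $f,f'\in K^{*}$, choose a large $D$ with $f,f'\in B(D)$ and $-D_{z}=\min(v_{z}(f),v_{z}(f'))$. Since $f+f'\in B(D)$, we see that $v_{z}$ is a valuation of $K$. Applying steps 2 and 3 to divisors with $D_{z}=0$, the leading coefficient is a ring homomorphism from the valuation ring onto $k_{z}$, whose kernel is the maximal ideal. Applying step 3 with $D_{z}=1$ and $D_{z'}=0$, we find $f\in K$ with $v_{z}(f)=-1$ and $v_{z'}(f)\geq 0$. Thus the valuations $v_{z}$ are normalized and pairwise inequivalent. They satisfy the product formula, because $F\s J^{0}$.

		By the theorem of Artin and Whaples \cite[Theorem 3]{aw45}, a field of characteristic $p$ with a non-empty family of inequivalent discrete valuations which have finite residue fields and satisfy the product formula is a global function field, and the family consists of all its places. This proves (ii).

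		The field of constants $k_{0}$ of $K$ is contained in $(F\cap\OO)\cup\{0\}=k$. The degree over $k_{0}$ of every place is divisible by $[k:k_{0}]$, and $K$ has a divisor of degree $1$ by F.~K.~Schmidt's theorem, hence $k_{0}=k$. Finally, $B(D)$ is the Riemann--Roch space of $D$ and it has $q^{\deg D+1-g}$ elements for every large $D$, thus the genus is $g$.
	\end{proof}
\end{proposition}

\section{From positive sections to curves}\label{slimit}

We go back to the notation of the introduction, and we fix a positive section $\sigma$. We first realize one finite quotient of $\Pi_{\sigma}$ at a time.

Let $E'\s E$ be an open normal subgroup, and let $G_{0}\s G\s E/E'$ be the images of $\Delta$ and $\Pi_{\sigma}$. The order of $G_{0}$ is prime to $p$, and $G/G_{0}$ is cyclic, generated by the class of $\sigma$. Say that a curve $U$ over a finite field \emph{realizes} $G$ if there is a homomorphism $\pp(U)\to G$ which maps the geometric fundamental group onto $G_{0}$ and sends the Frobenius of the base field to the class of $\sigma$ in $G/G_{0}$.

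\begin{proposition}\label{finite}
	There exists a curve of type $(g,r)$ over $k$ which realizes $G$.
	\begin{proof}
		Let $\Gamma'$ be the image of $E'$ in $\Gamma$. For every $i\geq 1$, apply Proposition~\ref{approx} with $N=i$ and with the subgroup of $\Gamma'$ of elements of degree divisible by $i!$. We get curves $U_{i}=X_{i}\setminus S_{i}$ over $k_{m_{i}}$ and finite sets $T_{i}\s U_{i}$, with
		\[m_{i}\equiv 1\pmod{i!}.\]
		In particular $m_{i}$ is eventually prime to any given integer, and $u^{m_{i}}\to u$ for every unit $u$ of a finite extension of $\Q_{\ell}$.

		By property (a), up to conjugation the subgroup $\pp(U_{i})\s E$ has image $G$, and $U_{i}$ realizes $G$. Let $K_{i}'/K_{i}$ be the corresponding $G$-extension of the function field of $X_{i}$. Put $e=[G:G_{0}]$ and $q'=q^{e}$. The field of constants of $K_{i}'$ has $q'^{m_{i}}$ elements. Its genus is bounded, by the tame Riemann--Hurwitz formula.

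		Fix a non-principal ultrafilter on the indices. Limits and the expression ``almost all $i$'' refer to it, and we identify two sequences if they agree for almost all $i$. Let $g'$ be the genus of almost all the $K_{i}'$.

		{\bf Step 1:} the system of places. Call a place of $K_{i}'$ \emph{marked} if it lies over $S_{i}\cup T_{i}$. By property (b), the number of marked places of a given degree is bounded independently of $i$. Let $C$ be the set of sequences $z=(z_{i})$ of marked places which have the same degree $d_{z}$ for almost all $i$. For each $d$, the elements of $C$ of degree $d$ form a finite set, which is in bijection with the marked places of degree $d$ of almost all the $K_{i}'$.

		Let $\kappa_{z,i}$ be the residue field of $z_{i}$ and $k_{z,i}$ its subfield with $q'^{d_{z}}$ elements, so that $[\kappa_{z,i}:k_{z,i}]=m_{i}$. Let $J_{z,i}$ be the multiplicative group of the completion at $z_{i}$, divided by the units whose residue has norm $1$ in $k_{z,i}$. The norm makes it an extension of $\Z$ by $k_{z,i}^{*}$. Define $k_{z}$ as the ultraproduct of the $k_{z,i}$, and $J_{z}$ as the group of elements of bounded valuation in the ultraproduct of the $J_{z,i}$. Similarly, let $k'\s k_{z}$ be the ultraproduct of the subfields with $q'$ elements of the $K_{i}'$.

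		We get a system of places over $k'$, provided that $C\neq\emptyset$, which we check in step 3. The group $G$ acts on it by automorphisms. Choose uniformizers at all the places of all the $K_{i}'$. They define elements $\varpi_{z}\in J_{z}$.

		{\bf Step 2:} characters and their $L$-series. Let $\tilde{\X}$ be the group of sequences $\chi=(\chi_{i})$ of Hecke characters of $K_{i}'$ whose orders divide a fixed integer $n$ prime to $p$, and which are unramified outside the places given by a fixed finite subset of $C$. The integer and the subset may depend on $\chi$.

		Each $\chi_{i}$ is tame. For $z\in C$ and $i$ large, the order of $\chi_{i}$ on $\kappa_{z,i}^{*}$ divides
		\[\gcd(n,|k_{z}|^{m_{i}}-1)=\gcd(n,|k_{z}|-1),\]
		hence the local component at $z_{i}$ factors through $J_{z,i}$. In the limit we get a character of $J$, which we also denote by $\chi$. If $m_{i}$ is prime to $d_{z}$, the norm $\kappa_{z,i}^{*}\to k_{z,i}^{*}$ restricts, on the constants of $K_{i}'$, to the norm onto the subfield with $q'$ elements. It follows that $\chi$ is trivial on $k'^{*}\s J$.

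		We claim that, $\ell$-adically and coefficient by coefficient,
		\begin{equation}\label{conv}
			L(\chi_{i},t)\to L(\chi,t).
		\end{equation}
		Modulo any given power of $t$, the product of the Euler factors at the marked places is equal to $L(\chi,t)$ for almost all $i$. The product of the remaining factors, evaluated at $t^{e}$, is the Artin $L$-series on $U_{i}\setminus T_{i}$ of the representation $\rho_{i}$ induced by $\chi_{i}$, that is
		\[\exp\sum_{j\geq 1}\frac{t^{j}}{j}\sum_{y\in(U_{i}\setminus T_{i})(k_{m_{i}j})}\on{tr}\rho_{i}(\Fr_{y}).\]
		The image of $\rho_{i}$ is contained in $\mu_{n}^{|G|}\rtimes G$ and its geometric image in $\mu_{n}^{|G|}\rtimes G_{0}$. Thus $\rho_{i}$ factors through a quotient of $\pp(U_{i}\setminus T_{i})$ of bounded order. By property (c), for fixed $j$ and large $i$ the inner sum is an algebraic integer divisible by $\ell^{i}$. Hence this series tends to $1$, and (\ref{conv}) follows.

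		{\bf Step 3:} there is an element of degree $1$. Taking $\chi=1$ in (\ref{conv}), we see that $(1-t)(1-q't)L(1,t)$ is a polynomial of degree $2g'$, with leading coefficient $q'^{g'}$. If $C$ were empty we would have $g'=1$ and $r=0$, which is impossible since then $g'\geq g\geq 2$.

		Since $C\neq\emptyset$, the series $L(1,t)$, which counts effective divisors, is not a polynomial. Its set of poles is then a non-empty subset of $\{1,1/q'\}$. If $d$ divides all the $d_{z}$, this set is stable under multiplication by $d$-th roots of unity, thus $d=1$. We may therefore choose a finite product $b$ of powers of the $\varpi_{z}$ which has degree $1$. It comes from idèles $b_{i}$ of degree $1$.

		Let $\X\s\tilde{\X}$ be the subgroup defined by $\chi(b)=1$. If $\chi\in\X$ is a non-trivial sequence, Example~\ref{classical} and (\ref{conv}) show that $L(\chi,t)$ is a polynomial of degree at most $2g'-2+\sum_{z\in\Sigma_{\chi}}d_{z}$. In particular $L(\chi,t)\neq L(1,t)$, thus $\chi$ is non-trivial on $J$, and hence on $J^{0}$.

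		{\bf Step 4:} restriction from $\X$ to the characters of $\OO/k'^{*}$ has finite kernel and is surjective. Let $\X_{0}$ be the kernel. Fix $d>2g'-2$ such that the number $N_{d}$ of effective divisors of degree $d$ on $C$ is not zero. If $\X'\s\X_{0}$ is a finite subgroup, consider the coefficient of $t^{d}$ in $\sum_{\chi\in\X'}L(\chi,t)$. It is equal to $N_{d}$ by the bound on the degrees, and it is a multiple of $|\X'|$ by orthogonality of characters. Since $\X_{0}$ is a torsion abelian group, it is finite.

		It follows that, for each prime $\ell'\neq p$, the $\ell'$-primary part of the group of divisor classes of degree $0$ of $K_{i}'$ has order at most $|\X_{0}|$ for almost all $i$. Otherwise, almost all of these groups would have a quotient of one and the same order greater than $|\X_{0}|$, and the characters of these quotients would give too many elements of $\X_{0}$.

		Now let $\theta$ be a character of $\OO/k'^{*}$. It involves finitely many places and its order $n$ is prime to $p$. Composing with the norms, we get for almost all $i$ a character of the unit idèles of $K_{i}'$, which is trivial on the constants by the remark on norms in step 2. Extend it to the idèle classes of degree $0$, discard the primary components at the primes not dividing $n$, and extend again by sending $b_{i}$ to $1$. By the bound on class groups, the resulting characters have bounded order for almost all $i$. They define an element of $\X$ which restricts to $\theta$.

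		{\bf Step 5:} the lattice. Let $F\s J^{0}$ be the common kernel of the characters in $\X$. Every element of $\tilde{\X}$ agrees on $J^{0}$ with an element of $\X$, and $G$ preserves $\tilde{\X}$, hence $G$ preserves $F$. Consider the homomorphism from $J^{0}$ to the profinite dual of $\X$. Its image is dense by step 3. By step 4 the image of $\OO$ is open and $F\cap\OO=k'^{*}$. Thus the homomorphism is surjective, $F$ is a lattice, and $\X$ is the group of all characters of $J/Fb^{\Z}$.

		Let us check that $F$ is self-dual of genus $g'$. We have already proved condition (i) of Definition~\ref{selfdual}. For $\chi\in\X$, each $\chi_{i}$ satisfies the functional equation of Example~\ref{classical}, with $q'^{m_{i}}$ in place of $q$ and with an idèle $\delta_{i}$ independent of $\chi$. We have $q'^{m_{i}}\to q'$. For $z\in\Sigma_{\chi}$, the Hasse--Davenport relation \cite[Chapter 11]{ir90} gives, for almost all $i$,
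		\[-\sum_{a\in\kappa_{z,i}^{*}}\chi_{i}(a)^{-1}\psi(\Tr a)=\Big(-\sum_{a\in k_{z}^{*}}\chi(a)^{-1}\psi(\Tr a)\Big)^{m_{i}}.\]
		The Gauss sum on the right divides $|k_{z}|$, so it is an $\ell$-adic unit, and $\tau_{z_{i}}(\chi_{i})\to\tau_{z}(\chi)$. Finally, $\chi\mapsto\lim\chi_{i}(\delta_{i})$ is a character of $\X$, hence it is the evaluation at some $\delta\in b^{2g'-2}J^{0}$. After clearing denominators for $\chi=1$, the functional equations are identities between Laurent polynomials of bounded degree. By (\ref{conv}), their limit is (\ref{fe}).

		{\bf Step 6:} the curve. Proposition~\ref{field} gives a function field $K'$ of genus $g'$, with field of constants $k'$, set of places $C$ and an action of $G$. For $z\in C$, let $G_{z}\s G$ be its stabilizer and $I_{z}$ the kernel of the action of $G_{z}$ on $k_{z}$. If $m_{i}$ is prime to $ed_{z}$, the field $\kappa_{z,i}$ is generated by $k_{z,i}$ and $k_{m_{i}}$. Hence, for almost all $i$, $G_{z}$ and $I_{z}$ are the decomposition and inertia groups of $z_{i}$ in $K_{i}'/K_{i}$.

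		In particular, $I_{z}$ is trivial outside the finite set $C_{S}$ of places for which $z_{i}$ lies over $S_{i}$. Since $C$ is infinite, $G$ acts faithfully on $K'$. Let $K$ be the fixed field. The subgroup $G_{0}$ acts trivially on $k'$, and the class of $\sigma$ acts as the Frobenius of $k'/k$ because $m_{i}\equiv 1$ modulo $e$ for large $i$. Thus $K$ is the function field of a smooth, proper, geometrically connected curve $X$ over $k$, and $G_{0}=\on{Gal}(K'/Kk')$.

		Let $S\s X$ be the image of $C_{S}$. The extension $K'/K$ is unramified outside $S$. For almost all $i$, the points of $S$ correspond to those of $S_{i}$, with the same degrees $ed_{z}/[G_{z}:I_{z}]$ and the same ramification indices $|I_{z}|$. Hence $\deg S=r$. Comparing the tame Riemann--Hurwitz formulas for $K'/K$ and $K_{i}'/K_{i}$, we find that $X$ has genus $g$. The curve $X\setminus S$ has type $(g,r)$ and realizes $G$.
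	\end{proof}
\end{proposition}

\begin{theorem}\label{main}
	If $\sigma$ is a positive section, there exist a curve $U$ of type $(g,r)$ over $k$ and an isomorphism $\pp(U)\simeq\Pi_{\sigma}$ over $G_{k}$.
	\begin{proof}
		As $E'$ varies, the groups $G$ form a filtered projective system with limit $\Pi_{\sigma}$. A curve which realizes one of them realizes the smaller ones too. There are finitely many isomorphism classes of curves of type $(g,r)$ over $k$, thus by Proposition~\ref{finite} a single curve $U$ realizes all of them.

		Since $\pp(U)$ is finitely generated, for each $G$ the homomorphisms $\pp(U)\to G$ as in the definition form a finite, non-empty set. An element of the projective limit of these sets is a homomorphism $\pp(U)\to\Pi_{\sigma}$ over $G_{k}$ which maps the geometric fundamental group onto $\Delta$. The geometric fundamental group is itself isomorphic to $\Delta$, and a surjective endomorphism of a finitely generated profinite group is bijective. Hence we have an isomorphism.
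	\end{proof}
\end{theorem}

\begin{corollary}\label{image}
	An extension of $G_{k}$ by $\Delta$ comes from a curve of type $(g,r)$ over $k$ if and only if it is isomorphic to $\Pi_{\sigma}$ for some positive section $\sigma$.

	The map $U\mapsto\pp(U)$ is a bijection from curves of type $(g,r)$ over $k$, up to isomorphism of schemes, to the groups $\Pi_{\sigma}$ with $\sigma$ positive, up to isomorphism of profinite groups.
	\begin{proof}
		If $x\in\M(k)$ corresponds to $U$ and $\sigma=\Fr_{x}$, the trace formula gives $\Lambda_{\sigma}(\Y)=|\Y_{x}(k)|$. Thus $\sigma$ is positive, and $\Pi_{\sigma}=\pp(U)$ by Proposition~\ref{facts}.(iii). The converse, and with it the surjectivity of the map, is Theorem~\ref{main}. Injectivity is \cite[Theorem 1]{st09}.
	\end{proof}
\end{corollary}

\begin{corollary}\label{zeta}
	Let $g\geq 2$ and $r=0$. A polynomial is the numerator of the zeta function of a curve of genus $g$ over $k$ if and only if it is equal to $\det(1-t\sigma\mid\on{H}^{1}(\Delta,\Q_{\ell}))$ for some positive section $\sigma$. For such a section, the determinant does not change if we replace $\ell$ with any other prime different from $p$.
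	\begin{proof}
		For a proper curve $X$ and any prime $\ell'\neq p$, the $G_{k}$-module $\on{H}^{1}(X_{\bar{k}},\Q_{\ell'})$ is $\on{Hom}(\Delta,\Q_{\ell'})$, with the action defined by the extension $\pp(X)$. Apply Corollary~\ref{image}.
	\end{proof}
\end{corollary}

\appendix
\section{Covers of configuration spaces}\label{app}

The following facts are well known. We indicate how to deduce them from the references, which are written for schemes or for ordered marked points. The notation is that of Section~\ref{sapprox}.

\begin{proposition}\label{facts}
	Let $\N$ be a connected finite étale cover of $\M_{n}$.
	\begin{enumerate}[(i)]
		\item The Frobenius elements of the points of $\N$, with all their conjugates, are dense in $\pi_{1}(\N)$.
		\item Let $\Y\to\N_{d}$ be a finite étale cover, $f:\Y\to\N$ the projection and $\mc{F}$ a lisse $\overline{\Q}_{\ell}$-sheaf on $\Y$. Then the sheaves $R^{i}f_{!}\mc{F}$ are lisse.
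		\item Let $\Delta_{n}$ be the prime-to-$p$ fundamental group of a geometric fiber of $\N_{1}\to\N$. The group $\pi_{1}(\N_{1})$ has a natural quotient which is an extension of $\pi_{1}(\N)$ by $\Delta_{n}$. For every point $x$ of $\N$, the inverse image in this quotient of the closed subgroup generated by $\Fr_{x}$ is $\pp(U\setminus T)$.
	\end{enumerate}
	\begin{proof}
		By ordering the points of $S\cup T$ and adding a level $\ell^{2}$ structure, we see that $\N$ has a cofinal system of connected Galois covers $Y$ which are quasi-projective schemes over $W$, finite étale over the stack $\M_{g,r+n}$ of curves with ordered marked points.

		(i) Let $Y$ be such a cover, with group $G$. The compactification $\overline{\M}_{g,r+n}$ is smooth and proper over $W$, and its boundary is a relative normal crossings divisor \cite{dm69}, \cite{knu83}. The generic points of the boundary have characteristic $0$, so Abhyankar's lemma \cite[Exposé XIII, 2.3 and 5.5]{sga1} applies. It shows that the normalization of $\overline{\M}_{g,r+n}$ in $Y$ has geometrically normal fibers over $W$. This normalization is proper and connected, thus its special fiber is connected, hence irreducible. Therefore $Y_{k}$ is connected. Given $c\in G$, the Lang--Weil estimates give, for suitable $m$, a point of $Y(\bar{k})$ on which the Frobenius of $k_{m}$ acts as $c$. It defines a point of $\N=[Y/G]$ over $k_{m}$ with Frobenius $c$.

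		(ii) After ordering the points of $T'$, taking a finite étale pushforward and passing to a direct summand, we may assume that $\Y$ is the space of $d$ ordered points. Then $f$ is a composition of families of punctured curves. By the Leray spectral sequence it is enough to treat one of them. Its base is smooth over $W$, hence normal with generic points of characteristic $0$. In this situation every lisse sheaf is tame along the punctures and its direct images with compact support are lisse, see \cite[4.7.1]{kat80}.

		(iii) Replace the kernel of $\pi_{1}(\N_{1})\to\pi_{1}(\N)$ with its maximal prime-to-$p$ quotient. This kernel does not change if we replace $\N$ with $Y$, and over $Y$ its maximal prime-to-$p$ quotient is $\Delta_{n}$ by \cite[Proposition 2.7]{sti05}. The last assertion follows by functoriality, since $G_{k_{m}}\to\pi_{1}(\N)$ is injective.
	\end{proof}
\end{proposition}

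\end{document}
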